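\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\up}{\uparrow}
\newcommand{\down}{\downarrow}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ng}{N_{\rm g}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sq}{\sum\nolimits'}

\title{\sf Screening of the impurity spin in the Kondo and Anderson--Holstein models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Kondo effect: the spin susceptibility of a magnetic impurity in a
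metal remains bounded as the temperature tends to zero. The result holds for the
Kondo model at every antiferromagnetic coupling $J$, and for the Anderson model,
with or without a Holstein phonon, at all values of its parameters. The proof
applies a complex, time-dependent Lang--Firsov transformation to the spin waves
of the Fermi sea. We also show that, for small $J$, the Curie law breaks down at
a temperature between $\ex^{-C/J}$ and $\ex^{-c/J}$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

A magnetic impurity in a metal is expected to lose its moment at low
temperature, however weak its antiferromagnetic coupling to the conduction
electrons. We first recall the simplest model of this effect and what is known
about it.

Let $\varLambda$ be a periodic cube in $\Z^d$, and let $(S^1,S^2,S^3)$ be a spin
$1/2$. The {\it Kondo Hamiltonian} is
\begin{equation}\label{Lattice}
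H_\varLambda=-\sum_{\la x,y\ra,\sigma}(c_{x\sigma}^*c_{y\sigma}+c_{y\sigma}^*c_{x\sigma})
-\mu\sum_{x,\sigma}c_{x\sigma}^*c_{x\sigma}
+\frac J2\sum_{i=1}^3S^i\,c_0^*\mathsf s^ic_0 .
\end{equation}
The first sum is over nearest neighbors, the $\mathsf s^i$ are the Pauli
matrices, and $c_0=(c_{0\up},c_{0\down})$. The response of $S^3$ to a magnetic
field acting on the impurity is
\[
\chi(\beta)=\lim_{\varLambda\uparrow\Z^d}\int_0^\beta
\frac{\Tr[\ex^{-(\beta-\tau)H_\varLambda}S^3\ex^{-\tau H_\varLambda}S^3]}
{\Tr[\ex^{-\beta H_\varLambda}]}\,d\tau .
\]
For $J=0$ one has the Curie law $\chi(\beta)=\beta/4$. The {\it Kondo effect} is
the assertion that $\chi(\beta)$ is bounded in $\beta$ for every $J>0$. The same
behavior is expected in Anderson's model \cite{And61}, where the impurity is an
interacting electron level, and when that level is coupled to a phonon
\cite{HM}.

Kondo \cite{Kondo} found that perturbation theory in $J$ diverges
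logarithmically as $\beta\to\infty$. The accepted picture is a flow to strong
coupling at a temperature that is exponentially small in $1/J$. It rests on
scaling arguments \cite{AYH,And70}, on Wilson's numerical renormalization group
\cite{Wilson}, and on the Bethe ansatz \cite{Andrei,TW}. The Bethe ansatz treats
integrable continuum models, and its thermodynamics uses the string hypothesis.

The rigorous results known to us are more limited. Mattis \cite{Mattis} showed
that the finite system has a singlet ground state. This does not prevent the
compensating spin from escaping to infinity as the volume grows. The Ohmic
spin-boson model, which is a bosonic substitute for \eqref{Lattice}, can be
analyzed through Ising chains with inverse-square interaction \cite{SD,ACCN}.
Benfatto, Gallavotti and Jauslin \cite{BGJ} exhibited the Kondo effect in a
hierarchical version of \eqref{Lattice}, whose renormalization map is explicit.
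We know of no earlier proof for \eqref{Lattice} itself, or for the Anderson model
at large $U$.

\subsection{Overview of results}

The following is a special case of our main theorem (Theorem \ref{Main}).

\begin{Thm}\label{Brief}
Let $d\ge1$, $|\mu|<2d$ and $\mu\notin\{2d-4j:j=0,\dots,d\}$. For the model
\eqref{Lattice}, the following hold.
\begin{itemize}
\item[\rm(i)] For every $J>0$, $\sup_{\beta>0}\chi(\beta)<\infty$.
\item[\rm(ii)] There are $c,C>0$ such that, for all sufficiently small $J>0$,
\[
\ex^{c/J}\le\sup_{\beta>0}\chi(\beta)\le\ex^{C/J}.
\]
\end{itemize}
\end{Thm}

Our method has a parallel in the one used by Miyao \cite{Miyao} for charge density
waves in the Holstein--Hubbard model. There, a Lang--Firsov transformation
\cite{LF} replaces a linear coupling to bosons by phases on bounded hopping
terms, and the bosons are then controlled in imaginary time by exact Gaussian
formulas. We apply a displacement to bosons that do not appear in \eqref{Lattice},
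namely the spin waves of the Fermi sea. We also let the displacement be complex
and depend on imaginary time. It then damps a spin flip by a power of the time,
while its Gaussian cost can be computed exactly.

Several other ingredients have precedents. The displacement of the density waves
of a Fermi sea is due to Schotte and Schotte \cite{SS}. Bounding correlations by
complex rotations is the method of McBryan and Spencer \cite{MS}, put in operator
form by Koma and Tasaki \cite{KT}. The link between the exponent of a spin flip
and the displaced spin underlies \cite{AYH}, and our iteration at small $J$ is a
one-sided form of the scaling argument of \cite{And70}. The new points are a
bound on the displaced spin that holds at every coupling, and a way of feeding
the decay of spin flips back into that bound.

\subsection{Organization}

Section \ref{S2} defines the models and states the main theorem. Section
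\ref{S3} chooses a convenient form of the bath and introduces a pressure $p(h)$.
Section \ref{S4} bounds its slope strictly below $1/2$. Section \ref{S5} converts
this bound into decay of correlations. Section \ref{S6} completes the proof.
Appendix \ref{App} treats the dependence on the bath.

\section{Basic setup and main theorem}\label{S2}

\subsection{Definition of the models}

We identify $\sigma=\up,\down$ with $+1,-1$. A {\it finite bath} is a finite
family of real numbers $(e_j,w_j)$. It determines
\[
H_{\rm b}=\sum_{j,\sigma}e_jc_{j\sigma}^*c_{j\sigma},\qquad
a_\sigma=\sum_jw_jc_{j\sigma},\qquad \nu=\sum_jw_j^2\delta_{e_j},
\]
where the $c_{j\sigma}$ are fermion annihilation operators. The Fermi level is
$0$. We consider two models.

\begin{description}
\item[(K)] The Kondo model. The impurity is a spin $1/2$, $J>0$, and
\[
H=H_{\rm b}+W,\qquad W=\frac J2\sum_iS^i\,a^*\mathsf s^ia .
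\]
\item[(AH)] The Anderson--Holstein model. The impurity consists of fermions
$d_\sigma$ and one boson $b$. With $n_\sigma=d_\sigma^*d_\sigma$,
$n=n_\up+n_\down$ and $S^i=\frac12d^*\mathsf s^id$,
\[
H=H_{\rm b}+e_{\rm d}n+Un_\up n_\down+gn(b+b^*)+\omega_0b^*b+W,\qquad
W=\sum_\sigma(d_\sigma^*a_\sigma+a_\sigma^*d_\sigma).
\]
Here $e_{\rm d},U,g\in\R$ and $\omega_0>0$. The case $g=0$ is the Anderson model.
\end{description}

Both Hamiltonians are invariant under global spin rotations. In both,
$[c_{j\sigma},W]=w_jO_\sigma$, where
$O_\sigma=\frac J2\sum_iS^i(\mathsf s^ia)_\sigma$ in (K) and $O_\sigma=d_\sigma$
in (AH). For $0\le\tau\le\beta$ we set
\[
\cC_\beta(\tau)=\frac{\Tr[\ex^{-(\beta-\tau)H}S^3\ex^{-\tau H}S^3]}{\Tr[\ex^{-\beta H}]},
\qquad
\Delta(\tau)=\int\frac{\ex^{-\tau e}}{1+\ex^{-\beta e}}\,d\nu(e),
\]
and $\chi(\beta)=\int_0^\beta\cC_\beta(\tau)\,d\tau$. The function $\cC_\beta$ is
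convex and symmetric about $\beta/2$, with values in $[0,1/4]$. We write
$|\tau|_\beta=\min\{\tau,\beta-\tau\}$.

\begin{Lemm}\label{Lip}
For two finite baths of total mass at most $m$, and $\beta\ge1$,
\[
\sup_\tau|\cC_\beta(\tau)-\cC'_\beta(\tau)|\le C\beta^2\sup_\tau|\Delta(\tau)-\Delta'(\tau)| .
\]
The constant depends only on $m$ and, in {\rm(K)}, on an upper bound for $J$.
\end{Lemm}

The proof is in Appendix \ref{App}. The lemma defines $\cC_\beta$ and $\chi$ for
any finite measure $\nu$ of compact support. One takes the limit along finite
baths whose measures converge weakly to $\nu$ within a fixed compact set. The
limit does not depend on the sequence, and the lemma remains valid for it.

\subsection{Basic assumptions}

We assume only that the bath is metallic.
\begin{description}
\item[(A. 1)] $\nu$ is a finite positive measure with compact support.
\item[(A. 2)] Near $0$, $\nu$ has a smooth and strictly positive density
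$\varrho$.
\end{description}
No regularity is required away from the Fermi level, and no particle-hole
symmetry is assumed.

\subsection{Main theorem}

\begin{Thm}\label{Main}
Assume {\rm(A. 1)} and {\rm(A. 2)}.
\begin{itemize}
\item[\rm(i)] In {\rm(K)} for every $J>0$, and in {\rm(AH)} for all values of the
parameters, there is $C<\infty$ such that
\[
\cC_\beta(\tau)\le C(1+|\tau|_\beta)^{-2}\qquad(\beta>0,\ 0\le\tau\le\beta).
\]
In particular, $\sup_\beta\chi(\beta)<\infty$.
\end{itemize}
In {\rm(K)} there are $J_0,c,C>0$, depending only on $\nu$, such that the
following hold for $0<J\le J_0$.
\begin{itemize}
\item[\rm(ii)] $\cC_\beta(\tau)\le\ex^{C/J}(1+|\tau|_\beta)^{-2}$ for all $\beta$
and $\tau$.
\item[\rm(iii)] If $2\le\beta\le\ex^{c/J}$, then
$\cC_\beta(\tau)\ge\frac14-CJ^2\log\beta$ for all $\tau$.
\end{itemize}
\end{Thm}

\begin{Rem}
The exponent $2$ in (i) is the one predicted by Fermi liquid theory. It cannot be
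improved, as the free case $U=g=0$ shows. The predicted logarithm of the
susceptibility at zero temperature is asymptotic to $1/(\varrho(0)J)$. Parts (ii)
and (iii) establish the order $1/J$ for $\log\sup_\beta\chi$, but we do not obtain
the coefficient.
\end{Rem}

\subsection{Example: the lattice model}

In \eqref{Lattice} we have $a_\sigma=c_{0\sigma}$. The limiting measure $\nu$ is
the distribution of $-2\sum_i\cos k_i-\mu$ for $k$ uniform on the torus. Under
the hypotheses of Theorem \ref{Brief}, $0$ is a regular value of this function
and lies in its range. Hence (A. 1) and (A. 2) hold. Theorem \ref{Brief} follows
from Theorem \ref{Main}, using (iii) at $\beta=\ex^{c/J}$ and adjusting the
constants.

\section{Connection to a chiral model}\label{S3}

\subsection{The strategy for the proof of Theorem \ref{Main}}

A uniform magnetic field $h$ changes the free energy of the impurity by an amount
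$-p(h)$. A free spin would give the slope $1/2$ at low temperature. The proof has
three steps.
\begin{description}
\item[(S. 1)] Show that $p(h)\le\frac12(1-\ve)|h|$ for small $h$, uniformly in the
temperature.
\item[(S. 2)] Deduce, by a Lang--Firsov transformation, that spin flips decay like
$\tau^{-\ve^2}$.
\item[(S. 3)] Use rotation invariance to conclude that the slope of $p$ vanishes at
$0$. A second application of (S. 2) then gives the exponent $1$ for each spin
operator.
\end{description}
The sign of $J$ matters only in (S. 1).

\subsection{Choice of the bath}\label{Bath}

Choose the unit of energy so that (A. 2) holds on $[-3,3]$. Let $0\le\zeta\le1$ be
smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
$V=\zeta\sqrt\varrho$. Then $\nu-V^2de$ is a positive measure supported in
$\{|e|\ge1\}$.

Fix $\beta\ge2$. We replace this measure by $n_{\rm g}\le C\beta^5$ atoms in
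$\{|e|\ge1\}$, moving each part of its mass by at most $\beta^{-5}$. This changes
$\Delta$ by at most $C\beta^{-4}$. By Lemma \ref{Lip}, it changes $\cC_\beta$ by at
most $C\beta^{-2}$. We call the resulting modes {\it gapped}. Let $\Ng$ be the
number of gapped particles with $e>0$ plus the number of gapped holes with $e<0$.

We realize $V^2de$ by a chiral fermion on a ring of length $L$. Its modes
$c_{k\sigma}$, $k\in\frac{2\pi}L(\Z+\frac12)$, act on the Fock space built over
the filled Dirac sea, with
$H_0=\sum_{k,\sigma}k:\!c^*_{k\sigma}c_{k\sigma}\!:\ \ge0$. For a Schwartz function
$u$ on $\R$, put
\[
\psi_\sigma^*(u)=\Big(\frac{2\pi}L\Big)^{1/2}\sum_k\hat u(k)c^*_{k\sigma},\qquad
\hat u(k)=\frac1{\sqrt{2\pi}}\int u(x)\ex^{-\im kx}dx,
\]
and let $\psi_\sigma(u)$ be its adjoint. Comparing the sum with an integral gives
\begin{equation}\label{psinorm}
\|\psi^*_\sigma(u)\|\le C\|(1+|x|)u\|_{L^2}\qquad(L\ge1).
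\end{equation}
Define $v$ by $\hat v=V$, and let $a_\sigma^*$ be the sum of $\psi_\sigma^*(v)$ and
the contribution of the gapped modes. Only finitely many modes are coupled to the
impurity. As $L\to\infty$, their measure converges to $V^2de$.

Until the end of Section \ref{S5}, $H=K+W$ is the Hamiltonian with this bath. We
add a constant to $K$ so that $\Tr[\ex^{-\beta H}]=1$. The length $L\ge\beta$ is
taken sufficiently large, depending on $\beta$ and the parameters. Constants $c,C$
do not depend on $\beta$ or $L$. In (K) with $J\le1$, they do not depend on $J$
either.

Let $\cS^i$ be $S^i$ plus the total spin of the gapped modes. It commutes with $K$
and $\Ng$, and $\pm(\cS^i-S^i)\le\Ng/2$. Let $v_1=-\im xv$, so that
$\hat v_1=V'$. We define
\[
Q^i=\cS^i-R^i,\qquad
R^i=\begin{cases}
\frac J4\sum_jS^j\,\psi^*(v_1)\mathsf s^i\mathsf s^ja+{\rm h.c.}&\text{in (K)},\\[2pt]
\frac12\psi^*(v_1)\mathsf s^id+{\rm h.c.}&\text{in (AH)}.
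\end{cases}
\]
Thus $hR^3$ is the first-order change of $W$ when $V(k)$ is replaced by
$V(k+\sigma h/2)$ for spin $\sigma$. The triple $(Q^i)$ transforms as a vector
under spin rotations. We have $\|W\|+\|R^i\|\le C$, and
$\|W\|+\|R^i\|\le CJ$ in (K). As usual, $A^\pm=A^1\pm\im A^2$ for a vector $A$.

\subsection{Norms and the pressure}

For $0<t\le\beta$, let $\|X\|_{(t)}$ be the Schatten norm of exponent $\beta/t$.
Let $\|X\|_{(0)}$ be the operator norm. H\"older's inequality \cite{Simon} and our
normalization give
\[
\|XY\|_{(t+s)}\le\|X\|_{(t)}\|Y\|_{(s)}\quad(t+s\le\beta),\qquad
\|\ex^{-tH}\|_{(t)}=1 .
\]
For bounded self-adjoint $X$, define
\[
P(X)=\beta^{-1}\log\Tr[\ex^{-\beta(H-X)}],\qquad p(h)=P(hQ^3).
\]
The functional $P$ is convex, increasing and $1$-Lipschitz in norm, and $P(0)=0$.
By rotation invariance $p$ is even. Hence $p\ge0$, and $p(h)/h$ is nondecreasing
for $h>0$. By the {\it propagator} of a time-dependent Hamiltonian $H(t)$ we mean
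the solution of $\partial_t\mathcal U(t,s)=-H(t)\mathcal U(t,s)$ with
$\mathcal U(s,s)=1$.

\begin{Lemm}\label{Basic}
\begin{itemize}
\item[\rm(i)] Let $X(t)$ be bounded and piecewise norm continuous. The propagator
of $H-X(t)$ satisfies, for $0<t-s\le\beta$,
\[
\|\mathcal U(t,s)\|_{(t-s)}\le\exp\int_s^tP(\mathrm{Re}\,X(u))\,du .
\]
\item[\rm(ii)] $P(\frac34\Ng)\le2\|W\|+C/\beta$, and $p(h)\le C|h|$ for $|h|\le1$.
\item[\rm(iii)] If $1\le\tau\le\beta$ and $|h|\tau\le1/2$, then
\begin{align*}
\big\|\ex^{-\tau(H-hQ^3)}-\ex^{-\tau H}\big\|_{(\tau)}&\le C|h|\tau,\\
\Big\|\ex^{-\tau(H-hQ^3)}-\ex^{-\tau H}
-h\int_0^\tau\ex^{-tH}Q^3\ex^{-(\tau-t)H}dt\Big\|_{(\tau)}&\le Ch^2\tau^2 .
\end{align*}
\item[\rm(iv)] Suppose that $|h(t)|\le1/2$, that $\|W(t)\|\le C$, and that $W(t)$
changes $\Ng$ by at most $2$. The propagator of $K-h(t)\cS^3+W(t)$ satisfies
$\|\cS^i\,\mathcal U(s+1,s)\|_{(1)}\le C$. In particular,
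$\|Q^i\ex^{-H}\|_{(1)}\le C$.
\end{itemize}
\end{Lemm}

\begin{proof}
(i) For constant $X$, $\ex^{-\delta(H-X)}$ is the strong limit of
$(\ex^{-\delta(H-\mathrm{Re}X)/m}\ex^{\im\delta\,\mathrm{Im}X/m})^m$. The second
factor is unitary. H\"older's inequality and the lower semicontinuity of Schatten
norms give the claim. In general, approximate $X(t)$ by step functions.

(ii) Removing $W$ changes each free energy by at most $\|W\|$. The gapped modes
are then free, so
$P(\frac34\Ng)\le2\|W\|+2\beta^{-1}n_{\rm g}\ex^{-\beta/4}$. The bound on $p$
follows from $\pm Q^3\le\Ng/2+C$ and convexity.

(iii) By (i) and (ii), the analytic function $z\mapsto\ex^{-\tau(H-zQ^3)}$ is
bounded by $C$ in $\|\cdot\|_{(\tau)}$ on the disc $|z|\le1/\tau$. Apply Cauchy's
estimates.

(iv) The operator $\ex^{(t-s)\Ng/4}\mathcal U(t,s)$ is the propagator of
$H-X(t)$, where
\[
X(t)=h(t)\cS^3+\tfrac14\Ng+W-\ex^{(t-s)\Ng/4}W(t)\ex^{-(t-s)\Ng/4}.
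\]
For $t\le s+1$ we have $\mathrm{Re}\,X(t)\le\Ng/2+C$. Now use (i), (ii) and
$\|\cS^i\ex^{-\Ng/4}\|\le C$.
\end{proof}

We call a pair $(\ve,E)$, with $0<\ve\le1$ and $0<E\le1/8$, {\it admissible} if
\begin{equation}\label{Adm}
p(h)\le\tfrac12(1-\ve)|h|\qquad(|h|\le E).
\end{equation}

\section{Estimate of the pressure}\label{S4}

\subsection{The displaced charge}

In this subsection we keep only the finitely many coupled modes, and we add
$-hS^3_{\rm tot}$ to the Hamiltonian, where $S_{\rm tot}$ is the total spin. In
(K) we represent the impurity by fermions $d_\sigma$ with $n_\up+n_\down=1$. Let
$N_\sigma$ be the total number of electrons of spin $\sigma$. Let $D_\sigma(h)$ be
its thermal expectation minus the corresponding expectation for the bath alone.

\begin{Lemm}\label{Disp}
There is $c_0>0$ such that $c_0\le D_\sigma(h)\le1-c_0$ for $|h|\le1/4$. In
{\rm(K)} with $J\le1$, one can take $c_0=cJ$.
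\end{Lemm}

\begin{proof}
{\it Step 1: height functions.} On the cyclic subspace of the orbital $a$, the
one-particle Hamiltonian of the bath is a Jacobi matrix. The orthogonal complement
decouples. We obtain a chain with the impurity at site $0$ and the normalized
orbital $a$ at site $1$. After changing the signs of orbitals, all hopping
amplitudes are negative. In (K), with $J'=J\|a_\sigma\|^2$ and with $n_{x\sigma}$
denoting the occupation of site $x$,
\[
W=-\frac{J'}2\big[(d_\up^*c_{1\up})(c_{1\down}^*d_\down)+{\rm h.c.}\big]
+\frac{J'}4\sum_\sigma(2n_{0\sigma}-1)n_{1\sigma}.
\]
In both models the Hamiltonian is therefore $A-\sum_iT_i$. Here $A$ conserves all
electron occupation numbers, and each $T_i$ is a positive multiple of a directed
hop or of an exchange term. Order the modes of spin $\up$ before those of spin
$\down$. Then every $T_i$ has nonnegative entries in the occupation basis.

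By the Trotter formula, we may replace the Gibbs operator by
$(\ex^{-\delta A}\prod_i(1+\delta T_i))^m$, with $\delta=\beta/m$, and let
$m\to\infty$ at the end. Expand the trace in the occupation basis. For a given
spin, let $\eta(x,r)$ be the number of electrons on the sites $0,\dots,x$ after
the $r$-th factor. The function $\eta$ is periodic in $r$. It is constrained by
\[
\eta(0,r)\in\{0,1\},\qquad \eta(x+1,r)-\eta(x,r)\in\{0,1\},
\]
and by the requirement that $\eta(x,r+1)-\eta(x,r)$ lie in $\{0\}$, $\{0,1\}$ or
$\{-1,0\}$, according to the factor and the site. These conditions are preserved
by pointwise maxima and minima.

Hopping amplitudes and one-body potentials give a weight that is the exponential
of an affine function of $\eta$. Such a weight $\pi$, even after multiplication by
positive functions of single variables $\eta(x,r)$, satisfies
\begin{equation}\label{Lat}
\pi(\eta\vee\eta')\,\pi(\eta\wedge\eta')=\pi(\eta)\,\pi(\eta').
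\end{equation}
By the FKG inequality \cite{FKG}, increasing functions are positively correlated
under $\pi$. By Holley's inequality \cite{Holley}, the conditional law given the
boundary values $\eta(0,\cdot)$ increases stochastically with these values. Note
that $N_\sigma$ is the height at the last site, so it is an increasing function.

{\it Step 2: comparison with static impurities.} Consider (AH). For a piecewise
constant path $n(t)$, the trace over the phonon is a constant times
\[
\exp\Big[\frac{g^2}2\int_0^\beta\!\!\int_0^\beta\mathcal D(t-t')n(t)n(t')\,dt\,dt'\Big],
\qquad \mathcal D(t)=\frac{\cosh\omega_0(\beta/2-|t|)}{\sinh(\beta\omega_0/2)} .
\]
This is the standard Gaussian formula; compare \cite[Appendix A]{Miyao}. We have
$\int_0^\beta\mathcal D=2/\omega_0$. Let $\ex^{-\mathcal A}$ be the product of this
factor and the factors coming from $e_{\rm d}$ and $U$. Changing $n_\sigma$ during
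one time step changes $\mathcal A$ by at most $\delta w_0$, where
$w_0=|e_{\rm d}|+|U|+4g^2/\omega_0$.

Condition on the path of the electrons of spin $-\sigma$. The law of the remaining
path is that of free electrons with impurity level $w_0$, multiplied by an
increasing function. It is also that of free electrons with level $-w_0$,
multiplied by a decreasing function. The FKG inequality gives
\begin{equation}\label{CompA}
D^{\rm lev}(w_0)\le D_\sigma(h)\le D^{\rm lev}(-w_0).
\end{equation}
Here $D^{\rm lev}(w)$ is the displaced charge of a free level of energy $w$, at
chemical potential $\sigma h/2$.

Consider (K), and condition on the path of the impurity spin. The two spin species
become independent. Since
\[
(2n_{0\sigma}-1)n_{1\sigma}=2\cdot\mathbf 1_{\{\eta(1)=2\}}-\eta(1)+\eta(0),
\]
each species has a law satisfying \eqref{Lat}, conditioned on its boundary values.
The extreme boundary values are the constants $1$ and $0$. They produce the static
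potentials $\frac J4a_\sigma^*a_\sigma$ and $-\frac J4a_\sigma^*a_\sigma$,
respectively. Hence
\begin{equation}\label{CompK}
D^{\rm pot}(-J/4)\le D_\sigma(h)\le1+D^{\rm pot}(J/4),
\end{equation}
where $D^{\rm pot}(w)$ is the charge displaced by the potential
$wa_\sigma^*a_\sigma$.

{\it Step 3: the static problem.} Let $F(z)=\int(z-e)^{-1}d\nu_L(e)$, where
$\nu_L$ is the measure of our finite bath. Each static displaced charge equals
$\int\xi(x)\varphi_\beta(x-\sigma h/2)\,dx$. Here
$\varphi_\beta(x)=\beta/(4\cosh^2(\beta x/2))$ is a probability density, and $\xi$
is the difference of the eigenvalue counting functions. Taking the arguments of
the ratios of characteristic polynomials gives
\[
\xi^{\rm lev}(x)=1-\frac1\pi\arg\big(x-w-F(x+\im0)\big),\qquad
\xi^{\rm pot}(x)=-\frac1\pi\arg\big(1-wF(x+\im0)\big).
\]
Thus $0\le\xi^{\rm lev}\le1$, while $|\xi^{\rm pot}|\le1$ and $w\xi^{\rm pot}\le0$.

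As $L\to\infty$, $F$ converges in the upper half-plane. The Poisson integrals of
the bounded functions $\xi$ therefore converge, and so the functions converge in
the weak-$*$ sense. For $|x|\le1/2$, the limiting $F$ satisfies
$\mathrm{Im}\,F(x+\im0)=-\pi V(x)^2\le-c$ and $|F(x+\im0)|\le C$. On this interval
the limiting functions consequently obey $c\le\xi^{\rm lev}\le1-c$ and
$|\xi^{\rm pot}|\ge c\min\{|w|,1\}$. The interval has mass at least $c$ under
$\varphi_\beta(\cdot-\sigma h/2)$. The lemma follows from \eqref{CompA} and
\eqref{CompK}.
\end{proof}

\subsection{An admissible pair}

\begin{Prop}\label{Start}
There is an admissible pair $(\ve,E)$ that does not depend on $\beta$ or $L$. In
{\rm(K)} with $J\le1$, one can take $\ve=c_1J$ and $E=c_2J$, with $0<c_2\le c_1$.
\end{Prop}

\begin{proof}
Choose $h\in\frac{4\pi}L\Z\cap[E,2E]$. Let $W_h$ be $W$ with $V(k)$ replaced by
$V(k+\sigma h/2)$ for spin $\sigma$. Then $K-h\cS^3+W_h$ differs from $H-hQ^3$ by
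at most $Ch^2$ in norm.

Relabel the chiral modes by $k'=k+\sigma h/2$. The mode $k'$ has coupling $V(k')$
and energy $k'-\sigma h/2$. Up to decoupled modes and a constant,
$K-h\cS^3+W_h$ is therefore the Hamiltonian of Lemma \ref{Disp}. Let
$\mathcal Z(h)$ be the partition function of that Hamiltonian divided by the one
of its bath. The decoupled modes and the constant cancel in this ratio. In the
original labeling, the chiral part of the bath does not depend on $h$. Hence
\[
p(h)\le\frac1\beta\log\frac{\mathcal Z(h)}{\mathcal Z(0)}
+\frac1\beta\log\frac{Z_{\rm g}(h)}{Z_{\rm g}(0)}+Ch^2,
\]
where $Z_{\rm g}$ is the partition function of the gapped modes.

The function $\log Z_{\rm g}$ is even, and its second derivative is at most
$\beta^2n_{\rm g}\ex^{-\beta/2}\le C$. By Lemma \ref{Disp},
$\beta^{-1}(\log\mathcal Z)'=\frac12(D_\up-D_\down)\le\frac12-c_0$. Thus
$p(h)/h\le\frac12-c_0+CE$. Take $\ve=c_0$, and let $E$ be a sufficiently small
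multiple of $c_0$. The monotonicity of $p(h)/h$ gives \eqref{Adm}.
\end{proof}

\section{Estimates of the spin flips}\label{S5}

\subsection{The Lang--Firsov transformation}

For $k\in\frac{2\pi}L\Z\setminus\{0\}$, let
$B_k=\frac12\sum_{\sigma,k'}\sigma\,c^*_{k'+k,\sigma}c_{k'\sigma}$. We use the
following standard facts \cite{ML,LM}. The operator $B_k(H_0+1)^{-1/2}$ is
bounded, $B_k^*=B_{-k}$, and
\begin{equation}\label{CCR}
[H_0,B_k]=kB_k,\qquad [B_{-k},B_{k'}]=\frac{kL}{4\pi}\delta_{kk'},\qquad
[B_k,\psi^*_\sigma(u)]=\frac\sigma2\psi^*_\sigma(\ex^{\im kx}u).
\end{equation}
For a trigonometric polynomial $f=\sum_{k\ne0}f_k\ex^{\im kx}$, put
$B(f)=\sum_kf_kB_k$.

Let $\mathfrak D=\bigcap_{r>0}\mathrm{dom}(\ex^{rH_0})$, with the norms
$\|\ex^{rH_0}\cdot\|$. The operator $B(f)$ is $H_0^{1/2}$-bounded and changes $H_0$
by a bounded amount. Hence the power series of $\ex^{B(f)}$ converges on
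$\mathfrak D$ and defines a continuous map of $\mathfrak D$. The usual identities
for exponentials of operators with scalar commutator hold there. Since $V$ has
compact support, $\ex^{rH_0}W\ex^{-rH_0}$ is bounded. The Dyson series of
$\ex^{-tH}$ in powers of $W$ therefore also converges in $\mathfrak D$.

Fix $0<q\le1/16$, $0<\lambda\le2$ and $1\le T\le\beta/2$. Let $\Sq$ denote
$\frac{2\pi}L$ times the sum over $k\in\frac{2\pi}L\Z\cap(0,q]$. For $0<t\le T$,
define
\[
f_t(x)=-\lambda\Sq\frac{\sinh(k(T-t)+\im kx)}{k\cosh kT},\qquad
f_{-t}=\overline{f_t}.
\]
On each of the two time intervals, $f_{t+s}(x)=f_t(x+\im s)$. The function
$\theta(t)=f_t(0)$ is real and even, and it extends continuously to $t=0$. Set
\[
\ell=\Sq\frac{\tanh kT}k,\qquad
h(t)=\theta'(t)=\lambda\Sq\frac{\cosh k(T-t)}{\cosh kT}\quad(t>0).
\]
We have $\tanh y\ge y/(1+y)$ and $\cosh k(T-t)\le2\ex^{-kt}\cosh kT$. Comparing
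the sums with integrals, and using $L\ge2T$, we get
\begin{equation}\label{Prof}
\begin{gathered}
\theta(0)=-\lambda\ell,\qquad \int_0^Th(t)\,dt=\lambda\ell,\qquad
\ell\ge\log(1+qT)-\pi,\\
0\le h(t)\le\min\{\lambda q,\,4\lambda q_t\},\qquad q_t:=\frac q{1+q|t|}.
\end{gathered}
\end{equation}

\begin{Prop}\label{LFProp}
Let $-T\le t_1\le\dots\le t_m\le T$, and let
\[
X=\ex^{-(T-t_m)H}S^+\ex^{-(t_m-t_{m-1})H}\cdots S^+\ex^{-(t_1+T)H}.
\]
Then
\begin{equation}\label{MSb}
\|X\|_{(2T)}\le\exp\Big[\sum_{j=1}^m\theta(t_j)+\frac{\lambda^2\ell}4
+2\int_0^Tp(h(t))\,dt+Cq\Big].
\end{equation}
For $m=1$ and $t_1=0$, the same bound holds with $Q^+$ in place of $S^+$, after
multiplying the right-hand side by $C$.
\end{Prop}

\begin{proof}
We conjugate by
\[
G_t=\exp\big[B(f_t)+\theta(t)\cS^3\big].
\]
All identities below hold on $\mathfrak D$.

{\it Step 1: the transformed evolution.} By \eqref{CCR},
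$\ex^{-sH_0}B(f_t)=B(f_{t+s})\ex^{-sH_0}$ on each of the two time intervals.
Conjugate the Dyson series term by term. For $s<t$ of the same sign, this gives
\[
G_t\ex^{-(t-s)H}G_s^{-1}=\mathcal U(t,s),
\]
where $\mathcal U$ is the propagator of $K-\theta'(t)\cS^3+W(t)$ and
$W(t)=G_tWG_t^{-1}$.

Put $\gamma_t=f_t-\theta(t)$. Since $W$ conserves $S^3_{\rm tot}$, the operator
$W(t)$ is obtained from $W$ by the replacements
\begin{equation}\label{Repl}
\psi_\sigma^*(v)\to\psi_\sigma^*(\ex^{\sigma\gamma_t/2}v),\qquad
\psi_\sigma(v)\to\psi_\sigma(\ex^{-\sigma\overline{\gamma_t}/2}v).
\end{equation}
In particular, it is bounded. We have $\gamma_t(0)=0$ and
$\partial_x\gamma_t(0)=-\im\theta'(t)$. For all real $x$,
\begin{gather*}
|\partial_x\gamma_t|\le Cq_t,\qquad |\partial_x^2\gamma_t|\le Cq_t^2,\\
|\mathrm{Re}\,\gamma_t(x)|\le2\Sq\min\{|x|,2/k\}\le4+4\log(1+|x|).
\end{gather*}
By Taylor's formula, both multipliers in \eqref{Repl} equal
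$1-\frac\im2\sigma\theta'(t)x$ up to an error of at most $Cq_t^2(1+|x|)^4$. Since
$v$ is a Schwartz function, \eqref{psinorm} yields
\[
\|W(t)-W-\theta'(t)R^3\|\le Cq_t^2 .
\]
The generator of $\mathcal U$ is thus $H-\theta'(t)Q^3$ up to an error $Cq_t^2$.
By Lemma \ref{Basic} (i),
\begin{equation}\label{Ubound}
\|\mathcal U(t,s)\|_{(t-s)}\le\exp\int_s^t\big[p(h(|u|))+Cq_u^2\big]du .
\end{equation}

{\it Step 2: the Gaussian factor.} At $t=\pm T$, the function $f_t$ is purely
imaginary and $\theta$ vanishes. Hence $G_{\pm T}$ is unitary. At $t=0$, write
$f=f_{0+}$. Then
\[
G_{0+}G_{0-}^{-1}=\ex^{B(f)}\ex^{-B(\bar f)}
=\ex^{B(f-\bar f)}\ex^{-[B(f),B(\bar f)]/2}.
\]
The operator $\ex^{B(f-\bar f)}$ is unitary. For $0<k\le q$, we have
$|f_{\pm k}|=\frac{2\pi}L\lambda\,\ex^{\pm kT}/(2k\cosh kT)$. Therefore, by
\eqref{CCR},
\[
[B(f),B(\bar f)]=-\sum_{k>0}\frac{kL}{4\pi}\big(|f_k|^2-|f_{-k}|^2\big)
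=-\frac{\lambda^2\ell}2 .
\]
So $G_{0+}G_{0-}^{-1}$ is $\ex^{\lambda^2\ell/4}$ times a unitary operator.

{\it Step 3: conclusion.} We have $G_tS^+G_t^{-1}=\ex^{\theta(t)}S^+$. Hence
$G_TXG_{-T}^{-1}$ is a product of propagators $\mathcal U$, of the operators
$\ex^{\theta(t_j)}S^+$, and of $G_{0+}G_{0-}^{-1}$. All these factors are bounded,
so the identity extends from $\mathfrak D$ to the whole space. H\"older's
inequality, \eqref{Ubound} and $\int_0^Tq_t^2dt\le q$ give \eqref{MSb}.

For $Q^+$, we have
$G_{0-}Q^+G_{0-}^{-1}=\ex^{\theta(0)}(\cS^+-\tilde R)$. Here $\tilde R$ is obtained
from $R^+$ by making the replacements \eqref{Repl} for both $v$ and $v_1$, so
$\|\tilde R\|\le C$. Lemma \ref{Basic} (iv) gives
$\|(\cS^+-\tilde R)\,\mathcal U(0,-1)\|_{(1)}\le C$. The other factors are bounded
as before.
\end{proof}

\subsection{A criterion for screening}

\begin{Prop}\label{Crit}
If $(\ve,E)$ is admissible, then
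$\cC_\beta(\tau)\le C_\ve(1+E|\tau|_\beta)^{-2}$. The constant $C_\ve$ does not
depend on $E$.
\end{Prop}

\begin{proof}
In this proof, constants may depend on $\ve$. For $A=S$ or $Q$, and
$1\le T\le\beta/2$, put $m_A(T)=\|\ex^{-TH}A^3\ex^{-TH}\|_{(2T)}$. By rotation
invariance, we may replace $A^3$ by $A^1=\frac12(A^++A^-)$. Since $A^-=(A^+)^*$,
\[
m_A(T)\le\|\ex^{-TH}A^+\ex^{-TH}\|_{(2T)}.
\]
We apply Proposition \ref{LFProp} twice, both times with $q=E/2$. Then $h(t)\le E$.

First take $\lambda=2\ve$. By \eqref{Adm} and \eqref{Prof}, the exponent in
\eqref{MSb} is at most
\[
-\lambda\ell+\frac{\lambda^2\ell}4+(1-\ve)\lambda\ell+C=-\ve^2\ell+C .
\]
Thus $m_Q(T)\le C(1+ET)^{-\alpha}$, with $\alpha=\ve^2/2$.

Let $2\le\tau\le\beta$ and $0<t<\tau$. By H\"older's inequality,
\[
\|\ex^{-tH}Q^3\ex^{-(\tau-t)H}\|_{(\tau)}\le C(1+E\min\{t,\tau-t\})^{-\alpha}.
\]
When the minimum is less than $1$, we use Lemma \ref{Basic} (iv) here. Lemma
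\ref{Basic} (iii) now gives, for $|h|\tau\le1/2$,
\[
\ex^{\tau p(h)}=\|\ex^{-\tau(H-hQ^3)}\|_{(\tau)}
\le1+C|h|\tau(E\tau)^{-\alpha}+Ch^2\tau^2 .
\]
For $0<|h|\le E$, choose $\tau=\min\{\beta,\frac12(E|h|)^{-1/2}\}$. We obtain
\begin{equation}\label{Improved}
p(h)\le C|h|\big[(|h|/E)^{\alpha/2}+(E\beta)^{-\alpha}\big].
\end{equation}

Now take $\lambda=2$. Since $h(t)\le CE/(1+Et)$, \eqref{Improved} implies
\[
\int_0^Tp(h(t))\,dt\le C+C(E\beta)^{-\alpha}\log(1+E\beta)\le C .
\]
The exponent in \eqref{MSb} is therefore at most $-\ell+C$, and
$m_S(T)\le C(1+ET)^{-1}$. For $2\le\tau\le\beta/2$,
\[
\cC_\beta(\tau)=\Tr\big[\ex^{-(\beta-2\tau)H}(\ex^{-\tau H/2}S^3\ex^{-\tau H/2})^2\big]
\le m_S(\tau/2)^2 .
\]
The remaining values of $\tau$ are covered by symmetry and by $\cC_\beta\le1/4$.
\end{proof}

\subsection{Growth of the effective coupling}

When $J$ is small, the constant $C_\ve$ for $\ve=c_1J$ is too large to give Theorem
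\ref{Main} (ii). The next lemma doubles $\ve$ at the price of lowering $E$. In this
subsection we consider (K) with $J\le1$.

\begin{Lemm}\label{Double}
There are $\ve_1,\kappa>0$, depending only on $\nu$, with the following property.
Let $(\ve,E)$ be admissible, with $c_1J\le\ve\le\ve_1$ and $E\le\ve$. If
$E'=E\ex^{-\kappa/\ve}\ge1/\beta$, then $(2\ve,E')$ is admissible.
\end{Lemm}

\begin{proof}
Let $M\ge2$ be a constant to be chosen below. Put $\ve_1=1/(2M)$, $\kappa=M+3$ and
\[
\tau=\frac2E\,\ex^{M/\ve},\qquad T=\frac\tau\ve,\qquad h_*=\frac\ve T .
\]
Then $h_*\ge E'$ and $\beta\ge T/\ve$. The constants $C$ below do not depend on
$M$. Let $\la\cdot\ra$ be the Gibbs state of $H_*=H-h_*Q^3$, and let
$A(t)=\ex^{tH_*}A\ex^{-tH_*}$ inside expectations. Write
$s=\la S^3\ra=\frac12(1-\eta)$.

Let $A,B$ be components of the impurity spin, and let $1\le t\le T-\tau/2$. Define
$X_t^{AB}=\ex^{-tH}A\,\ex^{-\tau H}B\,\ex^{-tH}$. By Lemma \ref{Basic} (iii),
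replacing $H$ by $H_*$ changes this operator by at most $Ch_*T=C\ve$ in
$\|\cdot\|_{(2t+\tau)}$. Since $p(h_*)\ge0$, H\"older's inequality gives
\begin{equation}\label{Transfer}
|\la A(\tau)B\ra|\le\|X_t^{AB}\|_{(2t+\tau)}+C\ve .
\end{equation}
The same holds for the difference of two such correlations.

{\it Step 1: decay of the transverse correlation.} For $t=\tau/2$, we have
$X_t^{S^+S^-}=YY^*$, where $Y=\ex^{-\tau H/2}S^+\ex^{-\tau H/2}$. Apply Proposition
\ref{LFProp} with $q=E/2$, $\lambda=2\ve$ and half-length $\tau/2$. Then
$\ell\ge M/\ve-C$ and $\|Y\|_{(\tau)}\le\ex^{-\ve^2\ell+Cq}$. Since $M\ve\le1/2$,
\begin{equation}\label{Upper}
\la S^+(\tau)S^-\ra\le\ex^{-2M\ve}+C\ve\le1-M\ve+C\ve .
\end{equation}

{\it Step 2: approximate isotropy.} Now let $t=T-\tau/2$. By the rotation
invariance of $H$,
\[
\|X_t^{S^1S^1}-X_t^{S^3S^3}\|_{(2T)}=\|X_t^{S^1S^1}-X_t^{S^2S^2}\|_{(2T)}
\le\|X_t^{S^+S^+}\|_{(2T)} .
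\]
Apply Proposition \ref{LFProp} with $q=1/\tau$, $\lambda=2$ and insertion times
$\pm\tau/2$. We have $\theta(\pm\tau/2)\le-2\ell+1$. The exponent in \eqref{MSb} is
at most $-4\ell+\ell+2\ell+C$, and $\ell\ge\log(1/\ve)-\pi$. The norm is therefore
at most $C\ve$. By \eqref{Transfer},
\[
\la S^1(\tau)S^1\ra\ge\la S^3(\tau)S^3\ra-C\ve\ge s^2-C\ve .
\]

{\it Step 3: the magnetization.} The function $t\mapsto\la S^-(t)S^+\ra$ is convex
on $[0,\beta]$, with values in $[0,1]$. It equals $\frac12-s$ at $t=0$. Hence its
value at $\tau$ is at most $\frac12-s+\tau/\beta$. Invariance under rotations about
the third axis gives
\[
\la S^+(\tau)S^-\ra=4\la S^1(\tau)S^1\ra-\la S^-(\tau)S^+\ra
\ge4s^2+s-\tfrac12-C\ve\ge1-\tfrac52\eta-C\ve .
\]
Together with \eqref{Upper}, this gives $\eta\ge\frac25(M-C)\ve$.

By the convexity of $P$ and Lemma \ref{Basic} (ii),
\[
\tfrac12\la\Ng\ra\le P(h_*Q^3+\tfrac12\Ng)-p(h_*)
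\le P(\tfrac34\Ng)+Ch_*\le C\ve .
\]
Here we used $\|W\|\le CJ\le C\ve$. Since also $\|R^3\|\le C\ve$, we conclude that
\[
\frac{p(h_*)}{h_*}\le\la Q^3\ra\le\frac12(1-\eta)+C\ve\le\frac12(1-2\ve),
\]
provided $M$ is large enough. The monotonicity of $p(h)/h$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{S6}

\subsection{The upper bounds}

For $\beta<2$, parts (i) and (ii) follow from $\cC_\beta\le1/4$. Let $\beta\ge2$.
Propositions \ref{Start} and \ref{Crit} give the bound in (i) for the bath of
Subsection \ref{Bath}, uniformly in large $L$. Let $L\to\infty$. By Lemma
\ref{Lip}, the limit differs from the correlation for $\nu$ by at most
$C\beta^{-2}$. Since $|\tau|_\beta\le\beta/2$, this proves (i).

For (ii), start from the pair $(c_1J,c_2J)$. Apply Lemma \ref{Double} with
$\ve=2^jc_1J$, $j=0,1,\dots$, until $\ve$ exceeds $\ve_1$. All the energies that
occur are at least
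\[
E_*=c_2J\exp\Big[-\sum_{j\ge0}\frac{\kappa}{2^jc_1J}\Big]\ge\ex^{-C/J}.
\]
If $\beta\ge1/E_*$, every application is permitted, so $(\ve_1,E_*)$ is admissible.
Proposition \ref{Crit} then gives
$\cC_\beta(\tau)\le CE_*^{-2}(1+|\tau|_\beta)^{-2}$. If $\beta<1/E_*$, the same
bound follows from $\cC_\beta\le1/4$. We return to $\nu$ as before. This proves
(ii).

\subsection{The Curie regime}

To prove (iii), we count the excitations that the impurity creates in the bath. By
(A. 1) and (A. 2), $\Delta(\tau)\le C/(1+|\tau|_\beta)$. By Lemma \ref{Lip}, it
suffices to treat finite baths that satisfy this bound. Extend $\Delta$
antiperiodically. Its $L^1$ norm over one period satisfies
$\|\Delta\|_1\le C\log\beta$. Let $\la\cdot\ra$ now be the Gibbs state of $H$, and
let $\mathsf T$ denote time ordering.

{\it Step 1: a one-fermion bound.} Let $X$ be a finite product of $2\times2$
impurity matrices of norm at most $1$, placed at arbitrary times. We have
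$[H,c_{j\sigma}]=-e_jc_{j\sigma}-w_jO_\sigma$, and $c_{j\sigma}$ commutes with the
impurity matrices. Solving this equation of motion with antiperiodic boundary
conditions gives
\[
\la\mathsf T\,a_\sigma(u)a^*_{\sigma'}(0)X\ra
=\delta_{\sigma\sigma'}\Delta(u)\la\mathsf TX\ra
-\int_0^\beta\Delta(u-t)\la\mathsf T\,O_\sigma(t)a^*_{\sigma'}(0)X\ra\,dt .
\]
Let $\varGamma(u)$ be the supremum of the modulus of the left-hand side over
$\sigma,\sigma'$ and $X$. It is bounded, by H\"older's inequality. The operator
$O_\sigma$ is a sum of two terms, each equal to $J/2$ times an impurity matrix of
norm at most $1$ times some $a_{\sigma''}$. Hence
$\varGamma\le|\Delta|+J\,|\Delta|*\varGamma$. If $\log\beta\le c/J$ with $c$ small,
then $J\|\Delta\|_1\le1/2$, and so
\begin{equation}\label{OO}
\|\varGamma\|_1\le2\|\Delta\|_1\le C\log\beta,\qquad
|\la O_\sigma(u)O_\sigma^*\ra|\le J^2\varGamma(u).
\end{equation}

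{\it Step 2: the number of excitations.} Normalize $H$ so that
$\varOmega=\ex^{-\beta H/2}$ has Hilbert--Schmidt norm $\|\varOmega\|_2=1$. Fix a
bath mode, with operator $c$, energy $e$ and weight $w$. Put
$f=(1+\ex^{\beta e})^{-1}$. For operators $X$ that commute with the fermion parity
$\varPi$, define
\[
\mathfrak bX=\sqrt{1-f}\,cX-\sqrt f\,Xc,\qquad
\mathfrak b'X=\sqrt f\,c^*X-\sqrt{1-f}\,Xc^* .
\]
These are the thermal annihilation operators of Araki and Wyss \cite{AW}. Indeed,
the maps $\mathfrak lX=cX$ and $\mathfrak rX=\varPi X\varPi c$, taken over all modes,
satisfy the canonical anticommutation relations on the Hilbert--Schmidt space. So
do $\mathfrak b=\sqrt{1-f}\,\mathfrak l-\sqrt f\,\mathfrak r$ and
$\mathfrak b'=\sqrt f\,\mathfrak l^*+\sqrt{1-f}\,\mathfrak r^*$.

These operators annihilate $\ex^{-\beta H_{\rm b}/2}\otimes M_2(\mathbb C)$. By
counting dimensions, this is their whole joint kernel. Let $\varOmega'$ be the
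orthogonal projection of $\varOmega$ onto it. The number operator is at least $1$
on the complement of the kernel, so
\[
\|\varOmega-\varOmega'\|_2^2\le\mathcal N
:=\sum_{\rm modes}\big(\|\mathfrak b\varOmega\|_2^2+\|\mathfrak b'\varOmega\|_2^2\big).
\]
Differentiating $\ex^{-et}\ex^{-tH}c\,\ex^{-(\beta/2-t)H}$ in $t$ gives
\[
\mathfrak b\varOmega=-w\sqrt{1-f}\int_0^{\beta/2}
\ex^{-et}\ex^{-tH}O_\sigma\ex^{-(\beta/2-t)H}dt .
\]
Moreover, $\mathfrak b'\varOmega=-(\mathfrak b\varOmega)^*$. Summing over the modes
and using \eqref{OO}, we find
\[
\mathcal N=2\sum_\sigma\int_0^\beta|u|_\beta\,\Delta(u)\la O_\sigma^*(u)O_\sigma\ra\,du
\le CJ^2\|\varGamma\|_1\le CJ^2\log\beta .
\]

{\it Step 3: conclusion.} The projection commutes with spin rotations. Hence
$\varOmega'$ is a multiple of $\ex^{-\beta H_{\rm b}/2}\otimes1$, and it commutes
with $S^3$. Therefore
\[
\frac14-\cC_\beta(\beta/2)=\frac12\big\|[S^3,\varOmega]\big\|_2^2
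=\frac12\big\|[S^3,\varOmega-\varOmega']\big\|_2^2\le\frac{\mathcal N}2 .
\]
Since $\cC_\beta$ attains its minimum at $\beta/2$, this proves (iii). \qed

\appendix
\section{Proof of Lemma \ref{Lip}}\label{App}

Couple the impurity to both baths at once, with weights $\sqrt{1-y}\,w_j$ and
$\sqrt y\,w_j'$, where $0\le y\le1$. The free bath Hamiltonian does not depend on
$y$. At $y=0$ and $y=1$, one of the two baths decouples. The function $\Delta$ of
the combined bath is $\Delta_y=(1-y)\Delta+y\Delta'$.

Let $X$ be $1$ or $S^3(\tau)S^3(0)$, and let $Z_y[X]$ be its unnormalized thermal
expectation. Expand $Z_y[X]$ in its absolutely convergent Dyson series in $W$, and
apply Wick's theorem to the bath. Each term is an integral of a polynomial in the
values of $\Delta_y$. In (K), a contraction within a single vertex vanishes,
because $\Tr\,\mathsf s^i=0$.

Differentiation in $y$ replaces one contraction by $\Delta'-\Delta$. The two
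vertices that it joins become $O_\sigma^*$ and $O_\sigma$. Resumming the series
gives
\[
|\partial_yZ_y[X]|\le\sup_\tau|\Delta'(\tau)-\Delta(\tau)|\,
\sum_\sigma\int_0^\beta\!\!\int_0^\beta
\big|Z_y[\mathsf T\,O_\sigma^*(t)O_\sigma(t')X]\big|\,dt\,dt' .
\]
By H\"older's inequality, the integrand is at most $\|O_\sigma\|^2Z_y[1]$. We have
$\|O_\sigma\|=1$ in (AH), and $\|O_\sigma\|\le J\sqrt m$ in (K). The derivative of
$Z_y[S^3(\tau)S^3(0)]/Z_y[1]$ is therefore bounded by
$C\beta^2\sup|\Delta'-\Delta|$. Integrating over $y$ proves the lemma. \qed

\end{document}
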